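# The critical catenoid conjecture and the Fraser–Li conjecture in genus zero

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The comparison method of Espinar, González-Ibáñez and Marín grew out of the work of Espinar and Marín on the overdetermined problem

$$\Delta v+2v=0,\quad v>0\ \text{ in }\Omega\subset\mathbb S^2,\qquad v=0,\quad |\nabla v|=1\ \text{ on }\partial\Omega. \tag{1}$$

That work was aimed at the critical catenoid conjecture. On an annulus it gives symmetry only under the extra hypothesis that $v$ has infinitely many maximum points. We remove this hypothesis and prove the conjecture.

The *critical catenoid* is the surface
$$\beta(\cosh y\cos t,\ \cosh y\sin t,\ y),\qquad |y|\le y_*,$$
where $y_*\tanh y_*=1$ and $\beta=(y_*\cosh y_*)^{-1}$. Fraser and Li [1] stated two conjectures about embedded free boundary minimal surfaces in the unit ball of $\mathbb R^3$. The first goes back to Nitsche.

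* The only such annulus is the critical catenoid.
* Every such surface has first Steklov eigenvalue $\sigma_1=1$.

### Previously known results

* Fraser and Li [1] proved $\sigma_1\ge 1/2$.
* Fraser and Schoen [2] proved that an annulus with $\sigma_1=1$ is the critical catenoid. Lima and Menezes [4] proved the analogue in spherical caps.
* Uniqueness was known under symmetry assumptions (McGrath; Kusner–McGrath [5]; Seo), for Morse index four (Devyver; Tran), and when the support function has infinitely many critical points (Espinar–Marín).
* Fernández, Hauswirth and Mira [6] constructed non-rotational *immersed* annuli.
* Embedded surfaces of genus zero were known to be radial graphs [5, 7], by the two-piece property [3].
* Simply connected solutions of (1) are hemispheres (Souam). Non-rotational solutions of higher connectivity exist (Hines–Kolesar–McGrath).
* For closed embedded minimal surfaces in $\mathbb S^3$, Yau's conjecture $\lambda_1=2$ was known for tori (by Brendle's theorem) and for surfaces with suitable large reflection groups (Choe–Soret; Kusner–McGrath).

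This account is from memory. I know of no earlier proof of the four statements below.

### New results

Let $M$ be the simply connected 3-dimensional space form of curvature $\kappa\in\{-1,0,1\}$. Put $\operatorname{sn}r=\sinh r,\ r,\ \sin r$ respectively. In polar coordinates $(r,\theta)$ set
$$x_0=\operatorname{sn}'r,\qquad x=(\operatorname{sn}r)\,\theta\in\mathbb R^3 .$$
Then $x_0^2+\kappa|x|^2=1$, and the metric is $\kappa\,dx_0^2+|dx|^2$. Let $B=\{r\le R\}$, with $R\le\pi/2$ if $\kappa=1$. Write $s=\operatorname{sn}R$ and $c=\operatorname{sn}'R$.

A *free boundary minimal surface* is a smooth minimal immersion $(X_0,X):\Sigma\to B$ of a compact connected orientable surface, such that the preimage of $\partial B$ is $\partial\Sigma\neq\emptyset$ and the outward conormal is $\eta=\partial_r$. It satisfies
$$\Delta X_0+2\kappa X_0=0,\qquad \Delta X+2\kappa X=0,\qquad \partial_\eta X=\tfrac cs X. \tag{2}$$
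Thus $X_1,X_2,X_3$ lie in the kernel of the form
$$Q(f)=\int_\Sigma\big(|\nabla f|^2-2\kappa f^2\big)-\frac cs\int_{\partial\Sigma}f^2,\qquad f\in H^1(\Sigma).$$
The *index* of a form is the largest dimension of a subspace on which it is negative definite. In the Euclidean unit ball, the index of $Q$ counts the Steklov eigenvalues below $1$, including $\sigma_0=0$.

**Theorem A.** *Let $B$ be a Euclidean ball or a spherical cap of radius $R<\pi/2$. Let $\Sigma$ be an immersed free boundary minimal annulus in $B$, each of whose boundary curves is simple. Then $\Sigma$ is embedded and rotationally symmetric. In particular, up to rotation, the critical catenoid is the only embedded free boundary minimal annulus in the unit ball of $\mathbb R^3$.*

**Theorem B.** *In any of the three geometries, let $\Sigma\subset B$ be an embedded free boundary minimal surface of genus zero that is not totally geodesic. Then $Q$ has index one and $\ker Q=\operatorname{span}(X_1,X_2,X_3)$. In particular, the conjecture $\sigma_1=1$ holds in genus zero, for any number of boundary components.*

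For the flat disc, $\sigma_1=1$ is classical.

**Corollary C.** *If $\overline\Omega$ is a smooth annulus and $v\in C^\infty(\overline\Omega)$ solves (1), then after a rotation*
$$\Omega=\{p\in\mathbb S^2:|p_3|<\tanh y_*\},\qquad v=\beta\,(1-p_3\operatorname{artanh}p_3).$$

Equivalently, the Alt–Caffarelli cone is the only homogeneous solution of the one-phase problem in $\mathbb R^3$ whose link is a smooth annulus.

**Corollary D.** *Let $\Sigma\subset\mathbb S^3$ be a closed connected embedded minimal surface of any genus. Suppose it is invariant under one reflection, whose mirror cuts it into halves of genus zero. Then $\lambda_1(\Sigma)=2$.*

**The idea.** Radial projection turns $Q$ into a quadratic form on $\mathbb S^2$ that annihilates linear functions. Up to sign, this form is a limit of mixed-volume forms of convex bodies. Minkowski's quadratic inequality then forces index one. Sections 3 and 4 carry this out. The idea was suggested by the work of Lovász and Izmestiev on Colin de Verdière matrices of convex polytopes. The known ingredients are credited and reproved where they are used.

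## 2. Preliminaries

Let $\nu=(N_0,N)$ be the unit normal of $\Sigma$ and let $A(e,e')=\langle\partial_e\nu,e'\rangle$. The *support function* is $u=\langle(\operatorname{sn}r)\partial_r,\nu\rangle$. We have $N_0=-\kappa u$, and the Codazzi equation gives the standard identities
$$\Delta N+|A|^2N=0,\qquad \Delta u+|A|^2u=0,\qquad u|_{\partial\Sigma}=0. \tag{3}$$

Since $\partial B$ is umbilic, $\partial\Sigma$ is a line of curvature. Along it, put $k=A(\eta,\eta)$ and $\theta=X/s$, and let $\tau$ be the unit tangent. Then $(\theta,\tau,N)$ is an orthonormal frame of $\mathbb R^3$, $\eta=(-\kappa s,c\theta)$, and
$$\partial_\tau\theta=\frac{\tau}{s},\quad \partial_\tau\tau=kN-\frac{\theta}{s},\quad \partial_\tau N=-k\tau,\quad \partial_\eta N=ck\,\theta,\quad \partial_\eta u=sk. \tag{4}$$

We use two elementary facts.

**(F1)** Suppose a symmetric form $b$ has index at most $j$ and is negative definite on a $j$-dimensional space $\mathcal N$. If $b(z,\mathcal N)=0$ and $b(z,z)=0$, then $z\in\ker b$. Indeed, $b\ge0$ on $\mathcal N^\perp$, so Cauchy–Schwarz applies there.

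**(F2)** A simple closed curve in $\mathbb S^2$ with nowhere vanishing geodesic curvature is strictly convex: each tangent great circle meets it only once. Hence its unit conormal is an injective map into $\mathbb S^2$.

**Lemma 1.** *Let $\Sigma$ be a compact connected surface, and let $\psi:\Sigma\to\mathbb S^2$ restrict to a smooth embedding on each boundary component. Suppose every point, including each boundary point, has a topological chart in which $\psi$ is $C^1$ with nonzero Jacobian. Then $\psi$ is injective.*

*Proof.* Let $\Gamma$ be a boundary component. By the inverse function theorem, $\psi$ maps a half-neighbourhood of each point of $\Gamma$ homeomorphically onto a half-neighbourhood on one side of the Jordan curve $\psi(\Gamma)$. The side is constant along $\Gamma$.

Glue to $\Gamma$ the closed disc on the other side, and extend $\psi$ by the inclusion of that disc. Doing this for every $\Gamma$ gives a local homeomorphism from a closed connected surface to $\mathbb S^2$. It is a covering map, hence a homeomorphism. ∎

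## 3. A spectral inequality on the two-sphere

Let $g$ be the round metric and $p$ the position vector of $\mathbb S^2$. A *linear function* is a function $\ell(p)=a\cdot p$. The next lemma is the spectral form of Minkowski's inequality, and the proof follows Hilbert's method [9].

**Lemma 2.** *Let $T$ be a smooth positive definite symmetric 2-tensor on $\mathbb S^2$ with $\operatorname{div}T=0$. Then the form $\int_{\mathbb S^2}\big(T(\nabla F,\nabla F)-(\operatorname{tr}T)F^2\big)$ has index one.*

*Proof.* For a symmetric tensor $C$, let $C^\#=(\operatorname{tr}C)g-C$ be its cofactor. Then
$$C^{\#\#}=C,\qquad \langle C^\#,C'\rangle=\langle C,C'^\#\rangle,\qquad \langle C^\#,C\rangle=2\det C.$$
Regard $C$ as the $\mathbb R^3$-valued one-form $e\mapsto Ce$. This form is closed exactly when $C$ is Codazzi, which in dimension two means $\operatorname{div}C^\#=0$.

Put $H_F=\nabla^2F+Fg$. Then $H_F=d(\nabla F+Fp)$, so $\operatorname{div}H_F^\#=0$. For any divergence-free symmetric $C$, the operator
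$$L_CF:=\langle C,H_F\rangle=\operatorname{div}(C\nabla F)+(\operatorname{tr}C)F$$
is formally self-adjoint and annihilates linear functions.

*Step 1: $T^\#=H_h$ for some $h>0$.* The form $T^\#$ is closed, so $T^\#=dY$ for some $Y:\mathbb S^2\to\mathbb R^3$ with $\int Y=0$. Put $h=Y\cdot p$. Since $dY\perp p$, we get $Y=\nabla h+hp$, so $H_h=T^\#$.

Along a unit speed great circle $\gamma$ starting at $p$,
$$\frac{d}{dt}\,Y(\gamma(t))\cdot p=-\sin t\;T^\#(\gamma',\gamma')<0\qquad(0<t<\pi).$$
Thus $h(p)>Y(p')\cdot p$ for all $p'\ne p$. Averaging over $p'$ gives $h(p)>0$.

*Step 2: $\ker L_T$ consists of the linear functions.* Suppose $\langle T,H_F\rangle=0$. Since $T>0$, at each point either $H_F=0$ or $\det H_F<0$. Self-adjointness with $C=H_F^\#$ gives
$$2\int h\det H_F=\int h\,\langle H_F^\#,H_F\rangle=\int F\,\langle H_F^\#,H_h\rangle=\int F\,\langle H_F,T\rangle=0.$$
Hence $H_F\equiv0$. So $\nabla F+Fp$ is constant and $F$ is linear.

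*Step 3.* Step 2 applies to $T_t=(1-t)g+tT$ for every $t\in[0,1]$. The eigenvalues of the elliptic operators $-L_{T_t}$ depend continuously on $t$, and exactly three of them vanish for each $t$. The number of negative eigenvalues is therefore constant. For $-L_g=-\Delta-2$ it is one. ∎

We need a version for degenerate tensors. Let $U$ be the unit tangent bundle of $\mathbb S^2$. For a finite positive measure $m$ on $U$, define
$$\mathcal B_m(F,G)=\int_U\big(dF_p(e)\,dG_p(e)-F(p)G(p)\big)\,dm(p,e).$$
Call $m$ *balanced* if $\mathcal B_m(\ell,G)=0$ for all linear $\ell$ and all smooth $G$. The rotation invariant measure $m_0$ is balanced, because its form is a multiple of $\int(\nabla F\cdot\nabla G-2FG)$.

**Proposition 3.** *If $m$ is balanced, then $\mathcal B_m$ has index at most one on $C^\infty(\mathbb S^2)$.*

*Proof.* Let $\chi_\varepsilon\ge0$ be a smooth approximate identity on $SO(3)$, and put
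$$m_\varepsilon=\int_{SO(3)}\chi_\varepsilon(O)\,O_*m\;dO+\varepsilon m_0 .$$
Rotations preserve the space of linear functions, so $m_\varepsilon$ is balanced. Since $SO(3)$ acts simply transitively on $U$, the measure $m_\varepsilon$ has a smooth positive density $\mu_\varepsilon$. Therefore
$$\mathcal B_{m_\varepsilon}(F,G)=\int_{\mathbb S^2}\big(T(\nabla F,\nabla G)-(\operatorname{tr}T)FG\big),\qquad T_p=\int_{|e|=1}\mu_\varepsilon(p,e)\,e\otimes e\,de,$$
with $T$ smooth and positive definite.

Since $\nabla^2\ell=-\ell g$, balance gives
$$0=\operatorname{div}(T\nabla\ell)+(\operatorname{tr}T)\ell=\langle\operatorname{div}T,\nabla\ell\rangle$$
for all linear $\ell$. So $\operatorname{div}T=0$, and $\mathcal B_{m_\varepsilon}$ has index one by Lemma 2.

Finally, $m_\varepsilon\to m$ weakly. If $\mathcal B_m$ were negative definite on a two-dimensional space of smooth functions, the same would hold for $\mathcal B_{m_\varepsilon}$ with $\varepsilon$ small. ∎

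## 4. Star-shaped surfaces

**Lemma 4.** *Let $Z:\Sigma\to\mathbb R^3\setminus\{0\}$ be smooth, with $\Delta Z+VZ=0$ for a scalar function $V$. Put $\rho=|Z|$, $\psi=Z/\rho$, and $\hat F=\rho\,(F\circ\psi)$ for $F\in C^\infty(\mathbb S^2)$. There is a finite positive measure $m_Z$ on $U$ such that*
$$\mathcal B_{m_Z}(F,G)=\int_\Sigma\big(\nabla\hat F\cdot\nabla\hat G-V\hat F\hat G\big)-\int_{\partial\Sigma}\frac{\partial_\eta\rho}{\rho}\,\hat F\hat G. \tag{5}$$
*For $\ell(p)=a\cdot p$,*
$$\mathcal B_{m_Z}(\ell,G)=\int_{\partial\Sigma}\rho^2\,(a\cdot\partial_\eta\psi)\,G\circ\psi. \tag{6}$$

*Proof.* The scalar product of the equation with $\psi$ gives $\Delta\rho+V\rho=\rho|d\psi|^2$. After integration by parts, the right side of (5) with $G=F$ becomes
$$\int_\Sigma\rho^2\Big(|\nabla(F\circ\psi)|^2-|d\psi|^2(F\circ\psi)^2\Big).$$

Choose a measurable orthonormal frame $e_1,e_2$ on $\Sigma$. Push the measure $\rho^2|d\psi(e_i)|^2\,d\mathrm{area}$ forward to $U$ by the map $\big(\psi,\ d\psi(e_i)/|d\psi(e_i)|\big)$, defined where $d\psi(e_i)\neq0$. The sum over $i=1,2$ is a measure $m_Z$ satisfying (5).

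Since $\hat\ell=a\cdot Z$, formula (6) follows from (5) and Green's formula. ∎

**Proposition 5.** *Let $\Sigma$ be an immersed free boundary minimal surface in $B$. Suppose each boundary curve is simple and $u\ne0$ in the interior. Then $\phi=X/|X|:\Sigma\to\mathbb S^2$ is injective, and $Q$ has index one.*

*Proof.* Choose $\nu$ so that $u>0$ in the interior. The map $X$ never vanishes, since $|X|\ge u$, and $|X|=s$ on $\partial\Sigma$. In polar coordinates one sees that the Jacobian of $\phi$ is $\pm u/|X|^3$. So $\phi$ is a local diffeomorphism in the interior.

*Injectivity.* Near $\partial\Sigma$ use coordinates $(\sigma,t)$, where $\sigma$ is arclength on the boundary and $t$ is the distance to it. By (2), $\partial_t\phi=0$ at $t=0$, so $\partial_t\phi/t$ extends smoothly to $t=0$. Hence $\phi$ is $C^1$ up to the boundary in the chart $(\sigma,t^2)$.

In this chart its Jacobian is a nonvanishing multiple of $u/t$. By (3) and Hopf's lemma, $u/t$ has a positive limit at $t=0$. Lemma 1 now shows that $\phi$ is injective.

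*The inequality.* Apply Lemma 4 with $Z=X$ and $V=2\kappa$. On the boundary, $\partial_\eta\phi=0$ and $\partial_\eta\rho/\rho=c/s$. Thus $m_X$ is balanced and
$$Q(\hat F)=\mathcal B_{m_X}(F,F).$$
By Proposition 3, $Q$ has index at most one on $\mathcal V=\{\hat F:F\in C^\infty(\mathbb S^2)\}$.

*Density.* The map $\phi$ is a diffeomorphism from the interior of $\Sigma$ onto an open set disjoint from $\phi(\partial\Sigma)$. So $\mathcal V$ contains $C_c^\infty(\operatorname{int}\Sigma)$, and its closure in $H^1$ contains $H_0^1(\Sigma)$.

Also, $\phi|_{\partial\Sigma}$ is a smooth embedding. Hence for each $f\in C^\infty(\Sigma)$ there is an $F$ with $\hat F=f$ on $\partial\Sigma$, and then $f-\hat F\in H^1_0$. So $\mathcal V$ is dense in $H^1(\Sigma)$, and $Q$ has index at most one.

The kernel elements $X_1,X_2,X_3$ are independent, because $\phi(\Sigma)$ has interior points. The lowest eigenvalue of the Robin problem associated with $Q$ is simple, so it must be negative. The index is exactly one. ∎

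To identify the kernel we use Cheng's nodal argument.

**Lemma 6.** *Let $\Sigma$ have genus zero and let $f\not\equiv0$ solve $\Delta f+2\kappa f=0$. If $\{f>0\}$ and $\{f<0\}$ are connected, then $df\neq0$ at every interior zero of $f$.*

*Proof.* At a critical zero $q$, the leading Taylor term of $f$ is a harmonic polynomial of degree at least two. So there are four short rays from $q$, in cyclic order, on which $f$ has signs $+,-,+,-$.

Join the ends of the positive rays within $\{f>0\}$, and the ends of the negative rays within $\{f<0\}$. This gives two loops that meet only at $q$ and cross there. That is impossible in a subset of $\mathbb S^2$. ∎

**Corollary 7.** *Under the hypotheses of Proposition 5, $\ker Q=\operatorname{span}(X_1,X_2,X_3)$.*

*Proof.* The surface embeds in $\mathbb S^2$, and $0$ is the second Robin eigenvalue. By Courant's theorem, each nonzero $f\in\ker Q$ satisfies the hypothesis of Lemma 6. For a fixed interior point $q$, the map $f\mapsto(f(q),df_q)$ is therefore injective on $\ker Q$. So $\dim\ker Q\le3$. ∎

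## 5. Proofs of Theorem B and Corollary D

The following two-piece property is due to Ros in $\mathbb S^3$ and to Lima–Menezes [3] in the Euclidean ball. Naff and Zhu [8] treated balls in space forms, and we use their idea of a conformal change.

**Lemma 8.** *If $\Sigma$ is embedded and $a\neq0$, then $\{a\cdot X>0\}$ is connected.*

*Proof.* Take $a=(0,0,1)$. Multiply the metric of $B^+=B\cap\{x_3>0\}$ by $w^2$, where $w=1/x_3$. Then $B^+$ becomes a closed half-space of $\mathbb H^3$ with totally geodesic boundary. For $\kappa=0$ this is the upper half-space model. For $\kappa=\pm1$, an isometry into the hyperboloid model is $(x_0,x)\mapsto(1,x_0,x_1,x_2)/x_3$.

In all cases $w''=w$ along unit speed hyperbolic geodesics, and the hyperbolic distance satisfies
$$\cosh\bar d=1+\frac{\kappa(x_0-x_0')^2+|x-x'|^2}{2x_3x_3'}.$$
The numerator is comparable to the squared distance in $B$.

Suppose $\Sigma_1,\Sigma_2$ are distinct components of $\{X_3>0\}$.

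*The function $\bar d$ is proper on $\Sigma_1\times\Sigma_2$.* Let $(q_1,q_2)$ converge in $\Sigma\times\Sigma$ to a pair outside $\Sigma_1\times\Sigma_2$. Then $X_3(q_1)X_3(q_2)\to0$. If the two limit points differ, $\bar d\to\infty$ by embeddedness.

If they coincide, join $q_1$ to $q_2$ by a segment in a convex chart. On this segment $X_3$ has a nonpositive interior minimum. Taylor's formula gives $X_3(q_i)\le C|q_1-q_2|^2$, so again $\bar d\to\infty$.

Hence $\bar d$ has a minimum $d>0$, attained on a compact set of pairs. Let $(q_1,q_2)$ be such a pair.

*The connecting geodesic is normal to both surfaces.* This is clear at interior endpoints. At a boundary endpoint, the direction $e$ of the geodesic leaving that point satisfies $\langle e,\eta\rangle\le0$ by convexity of $B^+$, and $\langle e,\eta\rangle\ge0$ by minimality of $d$. So the geodesic is normal to $\Sigma$ there, and it lies entirely in $\partial B$.

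*Parallel surfaces.* Move a small neighbourhood of each $q_i$ a distance $d/2$ along its normal geodesics, towards the other surface. No focal point occurs, since minimality of $d$ bounds the principal curvatures at $q_i$ in that direction by $\coth d$. We obtain smooth surfaces $P_1,P_2$ that are tangent at the midpoint. Neither enters the region swept out by the other, again by minimality of $d$. In the boundary case, both have their boundary on $\partial B$ and meet it orthogonally.

Let $\bar H$ be the hyperbolic mean curvature of the moving surface, defined as the divergence of the forward normal. Put $z=2w'/w$. Then
$$\bar H'\le2-\tfrac12\bar H^2,\qquad z'=2-\tfrac12z^2 .$$
The mean curvature in the original metric is $w(\bar H-z)$. It vanishes initially, so by ODE comparison it is nonpositive on $P_1$ and $P_2$.

Write $P_1$ and $P_2$ as graphs of functions $h_1\le h_2$ over a disc or half-disc. Then $h_1$ is a subsolution and $h_2$ a supersolution of the minimal surface equation, and they agree to first order at a point. The strong maximum principle, or Hopf's lemma in the boundary case, gives $h_1=h_2$ near that point.

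Thus the set of points of $\Sigma_1$ at distance $d$ from $\Sigma_2$ is nonempty, compact and open in $\Sigma$. This contradicts the connectedness of $\Sigma$. ∎

**Proof of Theorem B.** Suppose $u(q)=0$ at an interior point. Then either $X(q)=0$ or the Jacobian of $X/|X|$ vanishes at $q$. In both cases $X,\partial_1X,\partial_2X$ are linearly dependent at $q$. So some $f=a\cdot X$ with $a\ne0$ has a critical zero at $q$.

Since $\Sigma$ is not totally geodesic, $f\not\equiv0$. This contradicts Lemmas 6 and 8. Hence $u\neq0$ in the interior, and Proposition 5 and Corollary 7 apply. ∎

**Proof of Corollary D.** We may assume $\Sigma$ is not a great sphere. Let the mirror be $\{x_0=0\}$. By symmetry and embeddedness, $\Sigma$ meets it orthogonally. So $\Sigma^+=\Sigma\cap\{x_0\ge0\}$ is a free boundary minimal surface of genus zero in the hemisphere, where $c=0$.

Split each eigenfunction of $\Sigma$ into its odd and even parts. Odd eigenfunctions are Dirichlet eigenfunctions of $\Sigma^+$. Their eigenvalues are at least $2$, because $X_0$ is a positive Dirichlet eigenfunction with eigenvalue $2$. Even eigenfunctions are Neumann eigenfunctions of $\Sigma^+$. By Theorem B, only the constants have eigenvalue below $2$. ∎

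## 6. Proof of Theorem A

Now $\kappa\in\{0,1\}$ and $c>0$. If $\kappa=0$, scale so that $R=1$.

Write $\Sigma=[0,y_1]\times\mathbb R/2\pi\mathbb Z$, with metric $\lambda^2(dy^2+dt^2)$. The Hopf differential is holomorphic and real on the boundary, so it is constant:
$$A=\alpha\,(dy^2-dt^2).$$
If $\alpha=0$, the annulus would be a covering space of a totally geodesic disc, which is impossible. So $\det A\ne0$ everywhere, and $k=\alpha/\lambda^2\neq0$ on the boundary.

### Step 1. The support function has a sign

Since $X_0>0$, the vectors $N,X_y,X_t$ are independent in $\mathbb R^3$. Since $\det A\neq0$, so are $N,N_y,N_t$. Hence $\psi=N/|N|$ is an immersion.

By (4), each boundary curve $\theta$ has nonzero geodesic curvature, and $\psi=N$ is its conormal. By (F2) and Lemma 1, $\psi$ is an embedding.

Let $D=\mathbb S^2\setminus\psi(\Sigma)$. Apply Lemma 4 to $Z=N$ and $V=|A|^2$, noting that $\rho=1$ and $\partial_\eta\rho=0$ on the boundary. Define
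$$\mathcal B^*(F,G)=\mathcal B_{m_N}(F,G)+c\int_D(\nabla F\cdot\nabla G-2FG).$$
This is the form of a positive measure on $U$. For $\kappa=0$ it is simply the form of $-\Delta-2$ on $\mathbb S^2$.

This measure is balanced. Indeed, for $F=a\cdot p$ the first term equals $\int_{\partial\Sigma}ck\,(a\cdot\theta)\,G\circ\psi$, by (4) and (6). The outward conormal of $D$ is $-\operatorname{sgn}(k)\theta$, and the length element of $\partial D$ is $|k|$ times that of $\partial\Sigma$. So the second term cancels the first. By Proposition 3 and density, $\mathcal B^*$ has index at most one on $H^1(\mathbb S^2)$. Also $\mathcal B^*(1,1)<0$.

Suppose $u$ changes sign. Define $F_\pm\in H^1(\mathbb S^2)$ by $\hat F_\pm=u^\pm$ on $\Sigma$ and $F_\pm=0$ on $D$. By (3) and (5), $\mathcal B^*$ vanishes on their span. Choose $F\ne0$ in this span with $\mathcal B^*(F,1)=0$. By (F1), $F\in\ker\mathcal B^*$.

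Thus $\Delta\hat F+|A|^2\hat F=0$. On $\{u>0\}$, $\hat F$ is a constant multiple of $u$. Unique continuation gives $\hat F=bu$ on $\Sigma$, with $b\ne0$. But then
$$0=\mathcal B^*(F,1)=b\int_{\partial\Sigma}\partial_\eta u=bs\alpha\int_{\partial\Sigma}\lambda^{-2}\ne0,$$
a contradiction.

So we may assume $u\ge0$. Since $\partial_\eta u\ne0$, the strong maximum principle gives $u>0$ in the interior. By Proposition 5 and Corollary 7, **$\Sigma$ is embedded, $Q$ has index one, and $\ker Q=\operatorname{span}(X_1,X_2,X_3)$.**

For $\kappa=0$, the Fraser–Schoen theorem quoted in the introduction now finishes the proof. The remaining steps give a version of the argument of [2, 4] that covers both geometries.

### Step 2. Three negative directions for area

The second variation of area is $S(f)=Q(f)-\int_\Sigma|A|^2f^2$. Its operator is $L=\Delta+|A|^2+2\kappa$.

For $a\in\mathbb R^3$ write $N_a=a\cdot N$, and similarly $X_a,\theta_a,\tau_a$. The function $J_a=X_0N_a-N_0X_a$ is the normal component of a Killing field. Together with (3), this gives
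$$LJ_a=0,\qquad LN_a=2\kappa N_a,\qquad Lu=2\kappa u .$$
On the boundary, (4) gives
$$J_a=cN_a,\qquad (\partial_\eta-\tfrac cs)J_a=k\theta_a-\tfrac1sN_a,\qquad (\partial_\eta-\tfrac cs)N_a=c\,(k\theta_a-\tfrac1sN_a).$$
Put $I_a=\int_{\partial\Sigma}N_a(k\theta_a-N_a/s)$. For constants $\xi$ and $b$, Green's formula yields
$$S(N_a+\xi J_a+bu)=-2\kappa\int_\Sigma(N_a+bu)^2+(c+2\xi+c\xi^2)\,I_a. \tag{7}$$

If $\kappa=1$, take $\xi=(s-1)/c$. Then the last term vanishes.

If $\kappa=0$, take $\xi=0$. Integrating $\partial_\tau(\theta_a\tau_a)=\tau_a^2+k\theta_aN_a-\theta_a^2$ gives $I_a=\int_{\partial\Sigma}(2\theta_a^2-|a|^2)$. By (2),
$$\int_{\partial\Sigma}\theta_a^2=\int_\Sigma|\nabla X_a|^2=\int_\Sigma(|a|^2-N_a^2).$$
Summing over an orthonormal basis gives $|\partial\Sigma|=2|\Sigma|$. Hence $I_a=-2\int_\Sigma N_a^2$.

By (4) and $k\ne0$, the function $N_a$ vanishes identically on $\partial\Sigma$ only if $a=0$. So in both cases (7) is negative for all $a\ne0$ and all $b$.

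Since $u>0$, we can choose $b=b(a)$ linearly so that $f_a=N_a+\xi J_a+b(a)u$ satisfies
$$\int f_a\lambda^{-2}\,dy\,dt=0,\qquad S(f_a)<0\quad(a\neq0). \tag{8}$$

### Step 3. Three negative directions for energy

Let $\mathbf X=X$ if $\kappa=0$, and $\mathbf X=(X_0,X)$ if $\kappa=1$. Correspondingly let $\mathcal H=(H^1)^3$ or $H_0^1\oplus(H^1)^3$. Define $\mathcal Q$ on $\mathcal H$ by summing $Q$ over the components.

The form $Q$ is positive definite on $H_0^1$, because there $Q(f)=\int X_0^2|\nabla(f/X_0)|^2$. So $\mathcal Q$ has index three by Step 1.

Call a smooth field $W$ *admissible* if it is tangent to $M$, and tangent to $\partial B$ along $\partial\Sigma$. Such a field lies in $\mathcal H$ and is the velocity of a variation $\mathbf X_\varepsilon:(\Sigma,\partial\Sigma)\to(M,\partial B)$. Differentiating the constraints twice and using (2) shows that $\mathcal Q(W)$ is the second derivative of the energy $\frac12\int|\nabla\mathbf X_\varepsilon|^2$.

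By (8), the Neumann problem
$$\zeta_{yy}+\zeta_{tt}=-2\alpha f_a\lambda^{-2},\qquad \zeta_y|_{\partial\Sigma}=0$$
is solvable. Put
$$W_a=f_a\nu+\zeta_y\mathbf X_y-\zeta_t\mathbf X_t .$$
This field is admissible and linear in $a$. The induced variation $\dot g$ of the metric satisfies
$$\dot g_{yt}=0,\qquad \dot g_{yy}-\dot g_{tt}=4\alpha f_a+2\lambda^2(\zeta_{yy}+\zeta_{tt})=0 .$$
So the trace-free part of the metric is $O(\varepsilon^2)$, and energy minus area is $O(\varepsilon^4)$. Therefore
$$\mathcal Q(W_a)=S(f_a)<0\qquad(a\neq0).$$

### Step 4. Symmetry

Write (2) in the coordinates $(y,t)$ and differentiate in $t$. For $W\in\mathcal H$ this gives
$$\mathcal Q(\mathbf X_t,W)=2\kappa\int_\Sigma(\lambda^2)_t\,\mathbf X\cdot W\,dy\,dt+\frac cs\int_{\partial\Sigma}\lambda_t\,\mathbf X\cdot W\,dt .$$
The right side vanishes for every admissible $W$, in particular for $W_a$ and for $\mathbf X_t$. By (F1), $\mathbf X_t\in\ker\mathcal Q$. By Step 1, $X_t=KX$ for a constant $3\times3$ matrix $K$.

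Both $X$ and $X_t$ now satisfy the boundary condition $\pm\partial_yf=(c/s)\lambda f$. Hence $\lambda_t=0$ on $\partial\Sigma$, and $\lambda$ and $k$ are constant on the circle $y=0$.

By (4), along this circle $X_t=K'X$ for a constant skew matrix $K'$. The values of $X$ on this circle span $\mathbb R^3$, since $k\ne0$. So $K=K'$, and
$$X(y,t)=e^{tK}X(y,0)$$
is a surface of revolution.

In $\mathbb R^3$, a nonflat minimal surface of revolution is part of a catenoid. It is elementary and well known that the only catenoidal annulus with free boundary in the unit ball is the critical one. ∎

## 7. Proof of Corollary C

The correspondence used here is known (Souam; Nadirashvili–Penskoi; Espinar–Marín). Define
$$X=\nabla v+vp\quad\text{on }\overline\Omega .$$
Then $dX=H_v$ is a trace-free Codazzi tensor, so it is the real part of a holomorphic quadratic differential. Differentiating $|\nabla v|^2=1$ along $\partial\Omega$ shows that its tangential–normal component vanishes there. In conformal cylinder coordinates, therefore, $H_v=\alpha(dy^2-dt^2)$ with $\alpha$ constant.

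If $\alpha=0$, then $v$ is linear and cannot vanish on two disjoint closed curves. So $\alpha\neq0$, and $X$ is an immersion with unit normal $p$. Its shape operator $H_v^{-1}$ is trace-free, so $X$ is minimal.

On the boundary, $|X|=1$ and $X\cdot p=0$. Since $|X|^2$ is strictly subharmonic, $|X|<1$ in the interior. Thus $X$ is a free boundary minimal annulus in the unit ball.

On $\partial\Omega$, the map $X=\nabla v$ is the unit conormal of $\partial\Omega$. Its derivative never vanishes, so both components of $\partial\Omega$ have nowhere vanishing geodesic curvature. By (F2), $X$ is injective on each of them.

By Theorem A, $X$ parametrizes the critical catenoid. Hence $\Omega$ is its Gauss image and $v=X\cdot p$ is its support function. These are the band and the function in the statement. ∎

**What remains open.** Theorem B does not cover positive genus, where radial projection cannot be injective. Theorem A is not claimed in hyperbolic balls, because there the $X_0$ component enters $\mathcal Q$ with a negative sign.
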